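\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{bm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\I{{\rm i}}
\def\e{\varepsilon}
\def\s{\sigma}
\def\ee{{\bm e}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\av#1{\langle #1\rangle}

\title{The graph bottleneck identity and Simon's inequality for vector spins of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-3em}
\begin{abstract}
Let the vertices of a connected weighted graph carry random unit vectors in $\R^N$ distributed according to the ferromagnetic $O(N)$ model, and let $s_{ij}$ be the mean scalar product of the vectors at $i$ and~$j$. For every $N\ge3$, we prove the \emph{transition inequality\/} $s_{ij}\,s_{jk}\le s_{ik}$, with equality exactly when $j$ separates $i$ from~$k$, and \emph{Simon's inequality\/} $s_{ik}\le\sum_{j\in B}s_{ij}\,s_{jk}$ for every set $B$ that separates $i$ from~$k$. Inequalities of these two types were known for $N\le4$. Thus $-\ln s_{ij}$ is a graph-geodetic distance that is additive across any separator $B$ up to $\ln|B|$. On the lattice $\Z^D$, we deduce for all these $N$ that finite susceptibility implies exponential decay of correlations and that the correlation length and the susceptibility diverge at the boundary of the phase of exponential decay.
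\end{abstract}

\section{Introduction}

For a matrix $S=(s_{ij})$ of vertex proximities with unit diagonal, there are two natural ways of comparing $s_{ik}$ with the products $s_{ij}\,s_{jk}$. The first is the \emph{transition inequality}
\begin{equation}
\label{e_trans}
s_{ij}\,s_{jk}\le s_{ik}.
\end{equation}
Chebotarev \cite{Che1} calls $S$ a \emph{transitional measure\/} if \eqref{e_trans} holds and becomes an equality (the \emph{graph bottleneck identity}) precisely when $j$ separates $i$ from~$k$. He showed that such measures generate graph-geodetic distances and found examples among the weights of paths, walks, and forests. The second is the \emph{separator inequality}, which deals with bottlenecks of more than one vertex:
\begin{equation}
\label{e_sep}
s_{ik}\le\sum_{j\in B}s_{ij}\,s_{jk}\quad\text{whenever $B$ separates $i$ from $k$.}
\end{equation}

We study both inequalities for the correlations of $N$-component spins, where they control the decay of correlations. For $N=1,2$, inequality \eqref{e_trans} follows from the results of Griffiths \cite{Gri} and Ginibre \cite{Gin}, and for $N=3,4$ from those of Dunlop \cite{Dun76} and Kunz, Pfister, and Vuillermot~\cite{KPV}. Inequality \eqref{e_sep} was proved for $N=1$ by Simon \cite{Sim}, refined by Lieb \cite{Lieb}, and extended to $N=2$ by Rivasseau~\cite{Riv}. Aizenman and Simon \cite{AS} obtained a version with a sum over the edges of a cut for $N\le4$. The proofs for $N=3,4$ split a spin into two parts of dimension at most two (for a recent account, see \cite[Appendix~A]{GdM}). To our knowledge, neither inequality was known for any $N\ge5$.

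In Section~\ref{s_main}, we prove \eqref{e_trans}, the graph bottleneck identity, and \eqref{e_sep} for all $N\ge3$ and all weighted graphs. The metric meaning of \eqref{e_sep} is explained in Section~\ref{s_dist}. The proofs use a comparison of longitudinal and transverse correlations, which is derived in Sections~\ref{s_tube} and~\ref{s_bounds} from the location of the zeros of the partition function. Section~\ref{s_latt} contains the consequences for lattices. We first fix the notation.

\smallskip
Let $G$ be a weighted undirected multigraph without loops on $V=\{1,\ldots,n\}$, and let $w_{ij}\ge0$ be the total weight of the edges joining $i$ and~$j$; all edge weights are positive. The least number of edges in a path from $i$ to $j$ is denoted by $\ell(i,j)$. A set $B\subseteq V$ \emph{separates\/} $i$ from $k$ if every path from $i$ to $k$ has a vertex in~$B$. The endpoints of the path count as its vertices.

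Throughout, $N\ge3$. A \emph{spin\/} $\s_i$ is a point of the unit sphere in $\R^N$. Its first two coordinates are denoted by $x_i$ and $y_i$, and $d\s$ is the product of the uniform probability measures on the spheres. For $v,v'\in\C^N$, the product $v\cdot v'=\sum_\mu v^\mu v'^\mu$ is bilinear; $e_1=(1,0,\ldots,0)$, and $\I$ is the imaginary unit. The \emph{partition function\/} of $G$ is the entire function
\begin{equation}
\label{e_Z}
Z(h)=\int\exp\Bigl(\sum_{a<b}w_{ab}\,\s_a\cdot\s_b+\sum_a h_a\cdot\s_a\Bigr)d\s,\qquad h\in(\C^N)^n.
\end{equation}
A \emph{field\/} is a vector $\eta\in[0,\infty)^n$. For $h_a=\eta_ae_1$, the integrand in \eqref{e_Z} divided by $Z(h)$ is a probability density. We write $\av\cdot^\eta$ for the corresponding mean and $\av\cdot$ if $\eta=0$. The \emph{matrix of spin correlations\/} $S=(s_{ij})$ of $G$ is given by
\begin{equation}
\label{e_s}
s_{ij}=\av{\s_i\cdot\s_j}=N\av{x_ix_j}.
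\end{equation}

By $\av\cdot_j$ we denote the mean for the graph $G-j$ in the field $\eta_a=w_{aj}$. This is the mean $\av\cdot$ conditioned on $\s_j=e_1$. Hence $\av f=\av f_j$ if $f$ is invariant under simultaneous rotations of all spins. The mean $\av\cdot_j$ is invariant under orthogonal transformations of the last $N-1$ coordinates.

For any four vertices, not necessarily distinct, put
$$
[ik|ab]=N^2\av{x_ix_ky_ay_b}.
$$
Every $O(N)$-invariant tensor of rank four is a combination of three products of Kronecker symbols, so
\begin{equation}
\label{e_tens}
N^2\av{\s_i^\kappa\s_k^\lambda\s_a^\mu\s_b^\nu}
=[ik|ab]\,\delta_{\kappa\lambda}\delta_{\mu\nu}+[ia|kb]\,\delta_{\kappa\mu}\delta_{\lambda\nu}+[ib|ka]\,\delta_{\kappa\nu}\delta_{\lambda\mu}.
\end{equation}
In particular,
\begin{equation}
\label{e_contr}
\av{(\s_i\cdot\s_k)(\s_a\cdot\s_b)}=[ik|ab]+N^{-1}\bigl([ia|kb]+[ib|ka]\bigr).
\end{equation}

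\section{The separator inequality and logarithmic\\ distances}
\label{s_dist}

In this section, $G$ is connected and $S$ is any symmetric matrix with unit diagonal and entries in~$(0,1]$.

\begin{defin}[cf.\ \cite{Che1}]
The \emph{logarithmic distance\/} of a transitional measure $S$ is $d(i,j)=-\ln s_{ij}$. A distance $d$ on $V$ is \emph{graph-geodetic\/} if the triples with $d(i,j)+d(j,k)=d(i,k)$ are exactly those in which $j$ separates $i$ from~$k$.
\end{defin}

In a graph without cut points, the graph-geodetic property says only that the nontrivial triangle inequalities are strict. The separator inequality makes some of them nearly tight.

\begin{prop}
\label{p_dist}
If $S$ is a transitional measure for $G$ that satisfies \eqref{e_sep}, then $d$ is a graph-geodetic distance, and every set $B$ separating $i$ from $k$ contains a vertex $j$ with
$$
d(i,k)\le d(i,j)+d(j,k)\le d(i,k)+\ln|B|.
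$$
\end{prop}

\begin{proof}
The first statement is a case of \cite[Theorems~1 and~2]{Che1}. For the second, take the $j$ that gives the largest term in~\eqref{e_sep}.
\end{proof}

The next lemma is Simon's iteration~\cite{Sim}.

\begin{lemma}
\label{l_iter}
Suppose that $S$ satisfies \eqref{e_sep}, $r$ is a positive integer, and $\sum_{j:\,\ell(i,j)=r}s_{ij}\le\theta$ for all~$i$. Then $s_{ik}\le\theta^{\lfloor\ell(i,k)/r\rfloor}$ for all $i$ and~$k$.
\end{lemma}

\begin{proof}
We show by induction on $t$ that $\ell(i,k)\ge tr$ implies $s_{ik}\le\theta^t$. This is clear for $t=0$. For $t\ge1$, the set $B=\{j:\ell(i,j)=r\}$ separates $i$ from $k$, and $\ell(j,k)\ge(t-1)r$ for $j\in B$. It remains to apply~\eqref{e_sep}.
\end{proof}

\section{Spin correlations provide a transitional\\ measure that satisfies the separator inequality}
\label{s_main}

The main results of the paper are the next two theorems.

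\begin{thm}
\label{t_trans}
For any $N\ge3$ and any connected weighted multigraph $G$, the matrix of spin correlations is a transitional measure for~$G$. More precisely, if $j\notin\{i,k\}$, then
\begin{equation}
\label{e_two}
(N-2)\av{y_iy_k}_j\le s_{ik}-s_{ij}\,s_{jk}\le N\av{y_iy_k}_j,
\end{equation}
where $\av{y_iy_k}_j$ is zero if $j$ separates $i$ from $k$ and positive otherwise.
\end{thm}

\begin{thm}
\label{t_sep}
For any $N\ge3$ and any connected weighted multigraph $G$, the matrix of spin correlations satisfies the separator inequality~\eqref{e_sep}.
\end{thm}

Both theorems rest on the following proposition, whose proof is postponed to Section~\ref{s_bounds}. Its lower bound on the covariance gives \eqref{e_trans}, and its upper bound gives~\eqref{e_sep}. In the proposition and the two lemmas after it, $G$ need not be connected.

\begin{prop}
\label{p_dom}
For any $G$, any field $\eta$, and all $i,k\in V$,
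$$
\bigl|\av{x_ix_k}^\eta-\av{x_i}^\eta\av{x_k}^\eta\bigr|\le\av{y_iy_k}^\eta.
$$
\end{prop}

We also need two standard facts: the first Griffiths inequality and the local Ward identity of~\cite{AS}.

\begin{lemma}
\label{l_pos}
In any field $\eta$, every monomial in the coordinates of the spins has a non-negative mean. Furthermore, $\av{y_iy_k}^\eta$ is positive if $G$ has a path from $i$ to $k$ and zero otherwise.
\end{lemma}

\begin{proof}
The exponential in \eqref{e_Z} expands into monomials with non-negative coefficients. The integral of a monomial is positive if all its exponents are even and zero otherwise. If there is a path from $i$ to $k$, then the product of $w_{ab}\,y_ay_b$ along it makes a positive contribution to $\av{y_iy_k}^\eta$. If there is none, then changing the sign of $y_a$ throughout the component of $i$ preserves the measure and changes the sign of~$y_iy_k$.
\end{proof}

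For $U\subseteq V$, let $R_U=\sum_{a\in U}(x_a\,\partial/\partial y_a-y_a\,\partial/\partial x_a)$.

\begin{lemma}
\label{l_ward}
For any polynomial $f$ in the coordinates of the spins,
$$
\av{R_Uf}^\eta=\sum_{a\in U}\eta_a\av{y_af}^\eta+\sum_{a\in U,\;b\notin U}w_{ab}\av{(y_ax_b-x_ay_b)f}^\eta.
$$
\end{lemma}

\begin{proof}
Let $H$ be the exponent in \eqref{e_Z} with $h_a=\eta_ae_1$. The operator $R_U$ generates simultaneous rotations of the spins in $U$. These preserve $d\s$, so $\int R_U(fe^H)\,d\s=0$, that is, $\av{R_Uf}^\eta=-\av{fR_UH}^\eta$. Edges with both ends in $U$ or both ends outside $U$ do not contribute to $R_UH$, and the other terms give the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_trans}]
By Lemma~\ref{l_pos}, $0<s_{ij}\le1$, and $s_{ii}=1$. If $j\in\{i,k\}$, then $j$ separates $i$ from $k$ and \eqref{e_trans} is an equality. Otherwise, conditioning on $\s_j=e_1$ gives
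$$
s_{ij}=\av{x_i}_j,\qquad s_{jk}=\av{x_k}_j,\qquad s_{ik}=\av{x_ix_k}_j+(N-1)\av{y_iy_k}_j.
$$
Now \eqref{e_two} is Proposition~\ref{p_dom} for $G-j$, and the statement about the sign of $\av{y_iy_k}_j$ is Lemma~\ref{l_pos} for $G-j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_sep}]
Let $B$ separate $i$ from~$k$. If $B$ contains $i$ or $k$, then $s_{ik}$ is one of the terms of the sum in~\eqref{e_sep}. So assume that $i,k\notin B$, and let $U$ be the vertex set of the component of $G-B$ that contains~$i$. Then $k\notin U$, and every edge leaving $U$ ends in~$B$. Lemma~\ref{l_ward} with $\eta=0$ and $f=y_ix_k$ gives, after multiplication by $N^2$,
\begin{equation}
\label{e_flow}
Ns_{ik}=\sum_{j\in B}\sum_{a\in U}w_{aj}\bigl([ia|kj]-[ij|ka]\bigr).
\end{equation}

We evaluate each term by conditioning on the spin at its own vertex~$j$. By \eqref{e_contr},
\begin{align*}
(1-N^{-1})\bigl([ia|kj]-[ij|ka]\bigr)
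&=\av{(\s_i\cdot\s_a)(\s_k\cdot\s_j)-(\s_i\cdot\s_j)(\s_k\cdot\s_a)}\\
&=\av{(\s_i\cdot\s_a)\,x_k-x_i\,(\s_k\cdot\s_a)}_j\\
&=(N-1)\av{y_ay_ix_k-y_ax_iy_k}_j,
\end{align*}
since the two terms $x_ix_ax_k$ cancel. Thus \eqref{e_flow} takes the form
\begin{equation}
\label{e_flow2}
s_{ik}=\sum_{j\in B}\sum_{a\in U}w_{aj}\bigl(\av{y_ay_ix_k}_j-\av{y_ax_iy_k}_j\bigr).
\end{equation}
By Lemma~\ref{l_pos}, the right-hand side does not decrease if we drop the subtracted terms and extend the inner sum to all $a\ne j$. Next, apply Lemma~\ref{l_ward} to the graph $G-j$, the field $\eta_a=w_{aj}$, the set of all vertices of $G-j$, and $f=y_ix_k$. Together with Proposition~\ref{p_dom}, it yields
$$
\sum_{a\ne j}w_{aj}\av{y_ay_ix_k}_j=\av{x_ix_k}_j-\av{y_iy_k}_j\le\av{x_i}_j\av{x_k}_j=s_{ij}\,s_{jk}.
$$
Summing over $j\in B$ we obtain~\eqref{e_sep}.
\end{proof}

\begin{corol}[of Theorems~\ref{t_trans} and~\ref{t_sep}]
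For any $N\ge3$ and any connected $G$, the function $d(i,j)=-\ln\av{\s_i\cdot\s_j}$ is a graph-geodetic distance. If $B$ separates $i$ from $k$, then
$$
0\le\min_{j\in B}\bigl(d(i,j)+d(j,k)\bigr)-d(i,k)\le\ln|B|.
$$
\end{corol}

\begin{proof}
Apply Proposition~\ref{p_dist}.
\end{proof}

\begin{remark}
By Theorem~\ref{t_trans}, inequality \eqref{e_sep} is an equality when $|B|=1$, so its coefficients cannot be reduced. In Lieb's refinement \cite{Lieb,Riv} for $N\le2$, the factors $s_{ij}$ are computed in the subgraph on $U\cup B$. We do not prove that refinement. Nor do we prove or use the monotonicity of $s_{ij}$ in the edge weights.
\end{remark}

\section{Gaussian averaging preserves a zero-free tube}
\label{s_tube}

Following Lieb and Sokal \cite{LS}, consider the tube
$$
\Omega=\bigl\{v\in\C^N:\ \re v^1>|(\im v^2,\ldots,\im v^N)|\bigr\},
$$
where $|\cdot|$ is the Euclidean norm. It is an open convex cone, and $\Omega+\overline\Omega\subseteq\Omega$. We call a polynomial on $(\C^N)^n$ \emph{stable\/} if it has no zeros in~$\Omega^n$. We will repeatedly use Hurwitz's theorem: a locally uniform limit of zero-free holomorphic functions on a domain is either zero-free or identically zero.

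\begin{thm}
\label{t_tube}
For any weighted multigraph, $Z$ is a locally uniform limit of stable polynomials and has no zeros in~$\Omega^n$.
\end{thm}

This is a theorem of Lee--Yang type~\cite{LY}. Such theorems are classical for $N\le3$ and for sufficiently anisotropic interactions \cite{DN,LS,FR}, and chains with even $N$ are treated in~\cite{Koz}. Here it serves as a tool. Since the cited results do not cover the case we need, we give a complete proof.

Fix two vertices $a\ne b$. For $v\in\C^N$, let $\hat v\in(\C^N)^n$ have $v$ in positions $a$ and $b$ and zeros elsewhere. Put
$$
\Delta=\Delta_{ab}=\sum_{\mu=1}^N\Bigl(\frac{\partial}{\partial h_a^\mu}+\frac{\partial}{\partial h_b^\mu}\Bigr)^2.
$$
Let $\ee=(e_1,\ldots,e_1)$ and let $\partial_\ee$ be the derivative in the direction~$\ee$. Note that $\zeta\ee\in\Omega^n$ whenever $\re\zeta>0$.

\begin{lemma}
\label{l_bdry}
If $F$ is stable, $F(0)=0$, and $c=\partial_\ee F(0)$ is real and positive, then $\re\Delta F(0)\ge0$.
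\end{lemma}

\begin{proof}
Write $F(\hat v)=g\cdot v+\frac12Q(v)+O(|v|^3)$, where $Q$ is a quadratic form. Then $\Delta F(0)$ is the trace of~$Q$. For $v\in\overline\Omega$ and small $\e>0$, the implicit function theorem provides a small solution $\zeta$ of $F(\zeta\ee+\e\hat v)=0$, and stability forces $\re\zeta\le0$. We have $\zeta=-\e\,g\cdot v/c+O(\e^2)$, and $\zeta=-\e^2Q(v)/(2c)+O(\e^3)$ if $g\cdot v=0$. Hence, for all $v\in\overline\Omega$,
\begin{equation}
\label{e_loc}
\re(g\cdot v)\ge0,\qquad\text{and}\qquad g\cdot v=0\ \Rightarrow\ \re Q(v)\ge0.
\end{equation}
The set $\overline\Omega$ contains the real linear space $E=\I\R\times\R^{N-1}$ and the vectors $(1,\I u)$ with $u\in\R^{N-1}$, $|u|\le1$. So the first part of \eqref{e_loc} gives $g=(\gamma_0,\I\gamma)$, where $\gamma_0\in\R$, $\gamma\in\R^{N-1}$, and $\gamma_0\ge|\gamma|$.

Assume first that $\gamma_0>|\gamma|$. Then $g\cdot g>0$; put $v_1=g/\sqrt{g\cdot g}$. The vectors $v=(\I u_0,u)\in E$ with $g\cdot v=\I(\gamma_0u_0+\gamma\cdot u)=0$ form a real space of dimension $N-1$, on which $v\cdot v=|u|^2-u_0^2$ is positive definite. Let $v_2,\ldots,v_N$ be an orthonormal basis of this space. Then $v_\mu\cdot v_\nu=\delta_{\mu\nu}$ for all $\mu$ and $\nu$, and therefore
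$$
\Delta F(0)=Q(v_1)+\cdots+Q(v_N).
$$
By \eqref{e_loc}, $\re Q(v_\mu)\ge0$ for $\mu\ge2$. To treat $v_1$, observe that $zv_1\in\Omega$ if $\re z>0$. The polynomial $\pi(z)=F(z\hat v_1)$ has $\pi(0)=0$ and $\pi'(0)=\sqrt{g\cdot g}>0$. It is the limit of $F(z\hat v_1+\delta\ee)$ as $\delta\downarrow0$, so it has no zeros with $\re z>0$. Denoting its nonzero roots by $z_l$, we get
$$
\re Q(v_1)=\re\pi''(0)=-2\pi'(0)\sum_l\re z_l^{-1}\ge0.
$$

If $\gamma_0=|\gamma|$, consider $F_\delta(h)=F(h+\delta h_a^1\ee)$ with $\delta>0$. This polynomial satisfies the assumptions of the lemma, and its vector $g$ is $(\gamma_0+\delta c,\I\gamma)$. Thus $\re\Delta F_\delta(0)\ge0$, and it suffices to let $\delta\downarrow0$.
\end{proof}

\begin{prop}
\label{p_heat}
If $P$ is a stable polynomial, then so is $P_t=e^{t\Delta}P$ for every $t\ge0$.\footnote{For products of half-planes, the generators of semigroups that preserve stability are classified in~\cite{Wei}.}
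\end{prop}

\begin{proof}
Suppose that the statement fails in the set $\mathcal P$ of stable polynomials of degree at most some fixed number. If $P\in\mathcal P$, $h'\in\Omega^n$, and $r>0$, then $\widetilde P(h)=P(h'+rh)$ belongs to $\mathcal P$, and $\widetilde P_{t/r^2}(\ee)=P_t(h'+r\ee)$. Hence the set
$$
\mathcal T=\{t\ge0:\ P_t(\ee)=0\text{ for some }P\in\mathcal P\}
$$
has the following property:
\begin{equation}
\label{e_scale}
P\in\mathcal P,\quad h'\in\Omega^n,\quad r>0,\quad P_t(h'+r\ee)=0\quad\Rightarrow\quad t/r^2\in\mathcal T.
\end{equation}
Every point of the open set $\Omega^n$ has the form $h'+r\ee$, so $\mathcal T$ is nonempty. By Hurwitz's theorem, the polynomials of norm one in $\mathcal P$ form a compact set, so $\mathcal T$ is closed. Since $0\notin\mathcal T$, it has a least element $t_0>0$.

Choose $P\in\mathcal P$ of the smallest degree such that $P_{t_0}(\ee)=0$, and put $F(h)=P_{t_0}(\ee+h)$. For $h\in\Omega^n$ we can write $\ee+h=h'+r\ee$ with $h'\in\Omega^n$ and $r>1$. Thus \eqref{e_scale} and the minimality of $t_0$ show that $F$ is stable.

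We claim that $\partial_\ee F(0)\ne0$. Since $F(0)=0\ne F(\ee)$, the polynomial $\partial_\ee P$ is not identically zero. For $h\in\Omega^n$, the roots of $\zeta\mapsto P(h+\zeta\ee)$ lie in the left half-plane, whence $\re(\partial_\ee P/P)\ge0$ on~$\Omega^n$. By the open mapping theorem, $\partial_\ee P/P$ has no zeros there, so $\partial_\ee P\in\mathcal P$. Its degree is smaller than that of $P$, so $\partial_\ee F(0)=(\partial_\ee P)_{t_0}(\ee)\ne0$, as claimed.

Normalize $P$ so that $\partial_\ee F(0)=1$. For $t$ near $t_0$, the equation $P_t(\zeta\ee)=0$ has a smooth solution $\zeta(t)$ with $\zeta(t_0)=1$ and $\zeta'(t_0)=-\Delta F(0)$. Applying \eqref{e_scale} with $0<r<\re\zeta(t)$ and $h'=(\zeta(t)-r)\ee$, we find that
$$
\re\zeta(t)\le\sqrt{t/t_0},
$$
with equality at $t=t_0$. The derivatives of the two sides at $t_0$ must therefore agree. This gives $\re\Delta F(0)=-1/(2t_0)<0$, contrary to Lemma~\ref{l_bdry}.
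\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_tube}]
The partition function of a single spin is
$$
\Phi(v)=\prod_{l=1}^\infty\bigl(1+v\cdot v/\lambda_l^2\bigr),
$$
where the $\lambda_l$ are the positive zeros of the Bessel function $J_{N/2-1}$ \cite[Sections~3.3, 15.25, and~15.41]{Wat}. If $v=(\gamma_0+\I u_0,\,u+\I\gamma)\in\Omega$, then $\gamma_0>|\gamma|$ and
$$
v\cdot v=\gamma_0^2-|\gamma|^2+|u|^2-u_0^2+2\I(\gamma_0u_0+\gamma\cdot u).
$$
When this number is real, we have $|u_0|\le|u|$, so it is positive. Hence the polynomials
$$
P^M(h)=\prod_{a\in V}\prod_{l\le M}\bigl(1+h_a\cdot h_a/\lambda_l^2\bigr)
$$
are stable. They converge to $\prod_a\Phi(h_a)$, and $|P^M(h)|\le\prod_a\Phi(|h_a|e_1)\le\exp\sum_a|h_a|$.

Let $A_{ab}$ be the operator that takes $F(h)$ to the mean of $F(h+\sqrt{w_{ab}}\,\hat\xi)$, where $\xi$ is a standard Gaussian vector in $\R^N$, and let $A=\prod_{a<b}A_{ab}$. On polynomials, $A_{ab}=\exp(\frac12w_{ab}\Delta_{ab})$, so $AP^M$ is stable by Proposition~\ref{p_heat}. On the other hand, $A_{ab}$ multiplies $\exp\sum_jh_j\cdot\s_j$ by
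$$
\exp\bigl(\tfrac12w_{ab}|\s_a+\s_b|^2\bigr)=e^{w_{ab}}\exp(w_{ab}\,\s_a\cdot\s_b),
$$
because the spins have unit length. Thus $A\prod_a\Phi(h_a)$ is a positive multiple of~$Z$. The bound on $P^M$ shows that the functions $AP^M$ are locally uniformly bounded and converge to this multiple pointwise, hence locally uniformly. Since $Z(\ee)>0$, Hurwitz's theorem completes the proof.
\end{proof}

\section{The zero-free tube implies bounds on\\ the correlations}
\label{s_bounds}

Put $u_a=x_a+\I y_a$ and $\bar u_a=x_a-\I y_a$. For $p,q\in\C^n$, let $Y(p,q)$ be the value of $Z$ at
$$
h_a=\bigl(p_a+q_a,\ \I(p_a-q_a),\ 0,\ldots,0\bigr),\quad\text{so that}\quad h_a\cdot\s_a=p_au_a+q_a\bar u_a.
$$
Rotations and reflections in the plane of the first two coordinates show that
\begin{equation}
\label{e_rot}
Y(e^{\I\alpha}p,\,e^{-\I\alpha}q)=Y(p,q),\qquad\alpha\in\R,
\end{equation}
and that $Y$ is real for real $p$ and~$q$. The next lemma is the Rayleigh inequality for functions with the half-plane property (cf.~\cite{Bra}). Zeros in complex vector fields were related to correlation inequalities for $N=2$ by Dunlop~\cite{Dun79}.

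\begin{lemma}
\label{l_ray}
At every real point $(p,q)$ with $Y(p,q)>0$, and for all $i,k\in V$,
$$
\frac{\partial^2\ln Y}{\partial p_i\,\partial p_k}\le0\le\frac{\partial^2\ln Y}{\partial p_i\,\partial q_k}.
$$
\end{lemma}

\begin{proof}
We have $h_a\in\Omega$ exactly when $\re p_a>0$ and $\re q_a>0$. By Theorem~\ref{t_tube}, $Y$ has no zeros in this product of half-planes and is a locally uniform limit of polynomials with the same property. The logarithmic derivative of such a polynomial in $p_i$ is a sum of terms $(p_i-z)^{-1}$ with $\re z\le0$. Therefore $\phi=Y^{-1}\partial Y/\partial p_i$ satisfies $\re\phi\ge0$ in this region.

By \eqref{e_rot}, $\phi(\I p,-\I q)=-\I\phi(p,q)$. Hence $\im\phi\le0$ if $\im p_a>0>\im q_a$ for all~$a$. By continuity, this persists at the boundary points of the latter region at which $Y\ne0$. At the given real point, $\phi$ and its derivatives are real. Replacing $p_k$ by $p_k+\I\e$ and letting $\e\downarrow0$ gives $\partial\phi/\partial p_k\le0$. Replacing $q_k$ by $q_k-\I\e$ gives $\partial\phi/\partial q_k\ge0$.
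\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_dom}]
Take $p=q=\eta/2$. Monomials of odd total degree in the variables $y_a$ have zero mean. Hence the two derivatives in Lemma~\ref{l_ray} are $\av{x_ix_k}^\eta-\av{x_i}^\eta\av{x_k}^\eta\mp\av{y_iy_k}^\eta$, respectively.
\end{proof}

This completes the proofs of Theorems~\ref{t_trans} and~\ref{t_sep}. The same lemma gives a matrix form of the Lebowitz inequality for four spins.

\begin{prop}
\label{p_four}
For any $i,k\in V$, the matrix $T=(t_{ab})$ with
$$
t_{ab}=s_{ia}\,s_{kb}+s_{ib}\,s_{ka}-[ia|kb]-[ib|ka]
$$
is positive semidefinite, and $|t_{ab}|\le2\sqrt{s_{ia}\,s_{kb}\,s_{ib}\,s_{ka}}$.
\end{prop}

\begin{proof}
By \eqref{e_rot}, each term of the Taylor series of $Y$ has the same degree in $p$ and in~$q$. So $Y(0,q)=Y(0,0)>0$, and at $p=0$,
$$
\frac{\partial^2\ln Y}{\partial p_i\,\partial p_k}
=\sum_{a,b}\Bigl(\tfrac12\av{u_iu_k\bar u_a\bar u_b}-\av{u_i\bar u_a}\av{u_k\bar u_b}\Bigr)q_aq_b
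=-\frac2{N^2}\sum_{a,b}t_{ab}\,q_aq_b.
$$
Here we used $N\av{u_i\bar u_a}=2s_{ia}$ and $N^2\av{u_iu_k\bar u_a\bar u_b}=4([ia|kb]+[ib|ka])$, which follow from \eqref{e_s} and~\eqref{e_tens}. Lemma~\ref{l_ray} applies for all real $q$ and gives the first statement. Consequently $t_{ab}^2\le t_{aa}t_{bb}$, while $t_{aa}\le2s_{ia}s_{ka}$ by Lemma~\ref{l_pos}.
\end{proof}

Combined with the transition inequality, this bounds the influence of a single edge.

\begin{corol}[of Theorem~\ref{t_trans} and Proposition~\ref{p_four}]
\label{c_der}
If $G$ is connected, then for all $i,k\in V$ and every edge $ab$,
$$
\biggl|\frac{\partial\sqrt{s_{ik}}}{\partial w_{ab}}\biggr|\le\frac{3}{2\sqrt{s_{ab}}}\bigl(\sqrt{s_{ia}\,s_{bk}}+\sqrt{s_{ib}\,s_{ak}}\,\bigr).
$$
\end{corol}

\begin{proof}
Let $\rho_0=\sqrt{s_{ik}s_{ab}}$, $\rho_1=\sqrt{s_{ia}s_{kb}}$, $\rho_2=\sqrt{s_{ib}s_{ka}}$, and
$$
\tau_0=[ik|ab]-\rho_0^2,\qquad\tau_1=[ia|kb]-\rho_1^2,\qquad\tau_2=[ib|ka]-\rho_2^2.
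$$
Applying Proposition~\ref{p_four} to the four vertices in different orders, we obtain $|\tau_\mu+\tau_\nu|\le2\rho_\mu\rho_\nu$ for $\mu\ne\nu$. Since $2\tau_0=(\tau_0+\tau_1)+(\tau_0+\tau_2)-(\tau_1+\tau_2)$, it follows that $|\tau_0|\le\rho_0\rho+\rho^2/4$, where $\rho=\rho_1+\rho_2$. Also, $0\le[ia|kb]+[ib|ka]\le\rho^2$. By \eqref{e_contr},
$$
\biggl|\frac{\partial s_{ik}}{\partial w_{ab}}\biggr|
=\bigl|\av{(\s_i\cdot\s_k)(\s_a\cdot\s_b)}-s_{ik}s_{ab}\bigr|
\le|\tau_0|+\frac{\rho^2}N\le\rho\,(\rho_0+\rho_1+\rho_2).
$$
Each $\rho_\mu$ is at most $\sqrt{s_{ik}/s_{ab}}$. For $\mu=0$ this holds because $s_{ab}\le1$, and for $\mu=1,2$ it follows from two applications of~\eqref{e_trans}. Dividing by $2\sqrt{s_{ik}}$ gives the result.
\end{proof}

\section{On spin correlations in lattices}
\label{s_latt}

Let $G$ be the torus $(\Z/L\Z)^D$, $L\ge3$, with weight $\beta>0$ on every nearest-neighbor edge. Given the other spins, the density of $\s_a$ lies between $e^{-4D\beta}$ and~$e^{4D\beta}$. For an edge $ab$, Lemmas~\ref{l_ward} and~\ref{l_pos} applied to $G-b$ give $s_{ab}=\av{x_a}_b=\sum_jw_{jb}\av{y_jy_a}_b\ge\beta\av{y_a^2}_b$. Therefore
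\begin{equation}
\label{e_edge}
\beta e^{-4D\beta}/N\le s_{ab}\le e^{4D\beta}-1.
\end{equation}

A \emph{limit correlation function\/} at $\beta$ is a pointwise limit $s(z)$, $z\in\Z^D$, of $s_{0z}$ along a sequence $L\to\infty$. Such limits exist by compactness, and they are positive by \eqref{e_edge} and~\eqref{e_trans}. Writing $\|z\|=\sum_\mu|z_\mu|$, define the \emph{mass\/} (the inverse correlation length) and the \emph{susceptibility\/} of $s$ by
$$
m_s=\liminf_{\|z\|\to\infty}\frac{-\ln s(z)}{\|z\|},\qquad\chi_s=\sum_{z\in\Z^D}s(z).
$$
The next theorem extends to all $N$ the bounds obtained in \cite{Sim,AS} for $N\le4$.

\begin{thm}
\label{t_latt}
For any $N\ge3$, any limit correlation function $s$, and any integer $r\ge1$,
\begin{equation}
\label{e_sand}
\max_{\|z\|=r}s(z)\le e^{-m_sr}\le\sum_{\|z\|=r}s(z).
\end{equation}
In particular, $\chi_s\ge1/m_s$, and $\chi_s$ is finite if and only if $m_s>0$. If $s(z)=o(\|z\|^{1-D})$, then $s$ decays exponentially.
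\end{thm}

\begin{proof}
Theorem~\ref{t_trans} and translation invariance give $s(z)^t\le s(tz)$ for all positive integers~$t$. Letting $t\to\infty$ yields the first inequality. Let $\theta$ be the sum in~\eqref{e_sand}. By Theorem~\ref{t_sep}, Lemma~\ref{l_iter} applies on every torus, and in the limit it gives $s(z)\le\theta^{\lfloor\|z\|/r\rfloor}$. Hence $m_s\ge-r^{-1}\ln\theta$, which is the second inequality. The remaining statements follow from \eqref{e_sand}, since there are $O(r^{D-1})$ points with $\|z\|=r$.
\end{proof}

We do not assume that the limit correlation function is unique. Let $m(\beta)=\inf m_s$ and $\chi(\beta)=\sup\chi_s$, where $s$ runs over all limit correlation functions at~$\beta$.

\begin{thm}
\label{t_crit}
For any $N\ge3$ and $D\ge1$, the sets $\{\beta:m(\beta)=0\}$ and $\{\beta:\chi(\beta)=\infty\}$ coincide and are closed in $(0,\infty)$. If $\beta_0$ belongs to them, then
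$$
1/\chi(\beta)\le m(\beta)=O\bigl(|\beta-\beta_0|^{1/D}\bigr)\quad\text{as }\beta\to\beta_0.
$$
\end{thm}

\begin{proof}
We use a differential inequality in the manner of Glimm and Jaffe \cite{GJ}, but for the sum $K_L(\beta)=\sum_k\sqrt{s_{0k}}$ over the torus. Summing the bound of Corollary~\ref{c_der} over $k$ and over all edges and using \eqref{e_edge}, we get
$$
|K_L'(\beta)|\le3D\sqrt{N/\beta}\;e^{2D\beta}K_L(\beta)^2.
$$
So the functions $1/K_L$ are locally Lipschitz, uniformly in~$L$. Consequently $1/K$ is locally Lipschitz, where $K(\beta)=\limsup_LK_L(\beta)\in[1,\infty]$. We claim that
\begin{equation}
\label{e_chain}
1/m(\beta)\le\chi(\beta)\le K(\beta)\le\coth^D\bigl(m(\beta)/4\bigr).
\end{equation}

The first inequality follows from Theorem~\ref{t_latt}, and the second from Fatou's lemma and $s_{0k}\le\sqrt{s_{0k}}$. For the third, we may assume that $m(\beta)>0$. Choose a sequence of tori along which $K_L(\beta)\to K(\beta)$ and the correlations converge to some~$s$. Since $m_s>0$, there are $r$ and $\theta<1$ such that $\sum_{\|z\|=r}s(z)<\theta$. The same inequality holds on all sufficiently large tori of the sequence, so Lemma~\ref{l_iter} gives an exponential bound on their correlations that is uniform in~$L$. By dominated convergence and \eqref{e_sand},
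$$
K(\beta)=\sum_z\sqrt{s(z)}\le\sum_ze^{-m(\beta)\|z\|/2}=\coth^D\bigl(m(\beta)/4\bigr).
$$

By \eqref{e_chain}, both sets in the theorem are equal to the zero set of the continuous function~$1/K$. If $1/K(\beta_0)=0$, then $\tanh^D(m(\beta)/4)\le1/K(\beta)=O(|\beta-\beta_0|)$, which gives the stated bound.
\end{proof}

\begin{corol}[of Theorems~\ref{t_latt} and~\ref{t_crit}]
For any $N\ge3$ and $D\ge3$, there is $\beta_c\in(0,\infty)$ such that all limit correlation functions decay exponentially for $\beta<\beta_c$, while the correlation length $1/m(\beta)$ and the susceptibility $\chi(\beta)$ tend to infinity as $\beta\uparrow\beta_c$ and are infinite at~$\beta_c$.
\end{corol}

\begin{proof}
For small $\beta$, the upper bound in \eqref{e_edge} and inequality \eqref{e_sand} with $r=1$ give $m(\beta)>0$. For large $\beta$, the theorem of Fr\"ohlich, Simon, and Spencer \cite{FSS} states that $L^{-D}\sum_ks_{0k}$ is bounded away from zero for large even~$L$. Then $K(\beta)=\infty$, and $m(\beta)=0$ by~\eqref{e_chain}. It remains to take for $\beta_c$ the least element of the closed set in Theorem~\ref{t_crit}.
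\end{proof}

\begin{remark}
Thus, for no $N\ge3$ can the phase of exponential decay end in a transition at which the correlation length stays bounded. We do not claim that the exponent $1/D$ is optimal, or that $m(\beta)=0$ for every $\beta>\beta_c$.
\end{remark}

\end{document}
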